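\documentclass[letterpaper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage[hmargin=2cm,vmargin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}

\newcommand\cB{{\mathcal B}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\cS{{\mathcal S}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\bC{{\mathbb C}}
\newcommand\bE{{\mathbb E}}
\newcommand\bP{{\mathbb P}}
\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\rd{{\mathrm d}}
\newcommand\rE{{\mathrm E}}
\newcommand\rP{{\mathrm P}}
\newcommand\imag{{\mathrm i}}
\newcommand\fF{{\mathfrak F}}
\newcommand\bfA{{\mathbf A}}
\newcommand\bfB{{\mathbf B}}
\newcommand\bfS{{\mathbf S}}
\newcommand\bfV{{\mathbf V}}
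\newcommand\bfc{{\mathbf c}}
\newcommand\bff{{\mathbf f}}
\newcommand\bfSigma{{\mathbf\Sigma}}
\newcommand\ve{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Optimal rates for billiards with random scatterers]{Optimal rates in the vector-valued almost sure invariance principle for Sinai billiards with random scatterers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a Sinai billiard whose scatterer configuration is redrawn at random as the particle moves, Stenlund proved a vector-valued almost sure invariance principle with error $o(n^\lambda)$, $\lambda>\frac14$. We find the true order of the error. Under his assumptions it is $O(\log n\sqrt{\log\log n})$, and an example shows that this order is attained. If the configurations obey a Hoeffding inequality, as independent sequences and rho-mixing Markov chains do, the error is $O(\log n)$, which is optimal for every observable with nonzero covariance. Both bounds hold in all dimensions and for almost every fixed sequence of configurations. In particular, we obtain the Koml\'os--Major--Tusn\'ady rate $O(\log n)$ for Sinai billiards with fixed scatterers.
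\end{abstract}

\maketitle

\section{Introduction}

Seen from afar, a particle moving among periodically placed convex scatterers with finite horizon resembles a Brownian particle. An almost sure invariance principle measures the resemblance: it constructs the two motions on one probability space and bounds their distance at time $n$. The benchmark is a random walk with independent, identically distributed, bounded steps. There the best possible error is $O(\log n)$, by the theorem of Koml\'os, Major and Tusn\'ady \cite{KMT} and its extensions to vectors \cite{Einmahl,Zaitsev}.

We study this question for a model due to Ayyer and Lebowitz. Two disks lie on a torus. One is fixed, and the other is moved to a new random position, close to a reference position, whenever the particle returns to a certain cross section. Stenlund \cite{S} proved an almost sure invariance principle for vector-valued observables of this model, with error $o(n^\lambda)$ for every $\lambda>\frac14$. His sequence of positions is exponentially rho-mixing and need not be stationary. The exponent comes from Gou\"ezel's theorem \cite{G}, which had improved on the vector-valued result of Melbourne and Nicol \cite{MN}.

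Smaller errors have since been obtained for \emph{scalar} observables and \emph{fixed} scatterers. Building on Berkes, Liu and Wu \cite{BLW}, Korepanov \cite{K} reached $o(n^\lambda)$ for every $\lambda>0$, and Cuny, Dedecker, Korepanov and Merlev\`ede \cite{CDKM} reached $O(\log^2n)$; see also \cite{CDKM2}. The authors of \cite{CDKM} conjecture that $O(\log n)$ is the correct rate, and leave this open even for the doubling map. On the probabilistic side, $O(\log n)$ is known for bounded functionals of geometrically ergodic Markov chains \cite{MR}, where exact regeneration is available, and polynomial rates below $n^{1/4}$ are known for vector-valued functionals of Bernoulli shifts \cite{KW}. For random and time-dependent maps, the invariance principles that we know of, such as \cite{DH,Su}, do not go below $n^{1/4}$. Local and central limit theorems for time-dependent billiards are proved in \cite{DPZ,DL}.

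Here we determine the optimal error for the random billiard, in every dimension. It is $O(\log n)$ for all the examples of random sequences given in \cite{S}, fixed scatterers among them. Under the general assumptions of \cite{S} the rate $O(\log n)$ turns out to be false, and the optimal one is $O(\log n\sqrt{\log\log n})$. The approximations hold for almost every sequence of positions separately. As in \cite{S}, the displacements of the moving disk must be small, and we take the growth lemma and the coupling construction for time-dependent billiards from \cite{SYZ}.

\bigskip
\noindent{\bf How the paper is organized.}
Section~\ref{sec:model} recalls the model. Section~\ref{sec:results} contains the theorems and an account of the method. The facts about billiards that we use are stated in Section~\ref{sec:prelim}, together with two general tools. The proofs are in Section~\ref{sec:proof}.

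\section{Mathematical description of the model}\label{sec:model}

The setting is that of \cite[Sections 1--2]{S}.

\subsection{The table}
View the torus as the unit square with opposite sides glued. A gray disk of radius $\bar R$ is centered at the corner. A white disk of radius $R$ has its center displaced by $\bfc$ from the center of the square, and $\bfc$ is \emph{admissible} if $|\bfc|<\ve$. We impose the no-overlap, finite horizon and free zone conditions:
\begin{gather*}
\max(\bar R,R+\ve)<\tfrac12,\qquad \bar R+R+\ve<\tfrac1{\sqrt2},\qquad \bar R\ge\tfrac1{2\sqrt2},\qquad \bar R+R-\ve\ge\tfrac12,\\
R+\ve<\frac{(1-2\bar R)^{1/2}-\bar R(1-2\bar R)}{2(1-\bar R)}.
\end{gather*}

\subsection{The cross section}
The cross section $\cM$ has eight components, with arclength $r$ and angle $\varphi$ from the normal as coordinates. Four are rectangles, made of the outgoing unit vectors on the four arcs of the gray disk. The other four consist of the \emph{clean passes} through the sides of the square, which are called transparent walls. These are the crossings for which the line of motion misses the gray disk within distance $\frac12$ on either side of the crossing point. If that point is at distance $s$ from an end of the side, the closure of the set of clean passes is $\{\min(s,1-s)\ge\bar R/\cos\varphi\}$. Hence every component of $\cM$ is convex, and $\cos\varphi$ is bounded away from zero on the transparent ones.

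\subsection{The billiard maps}
For admissible $\bfc$, let $F_\bfc:\cM\to\cM$ be the first return map of the billiard flow and $\cS_\bfc$ its singularity set. Each $F_\bfc$ is invertible, conjugate to its inverse by time reversal, and mixing for the invariant probability measure $\rd\mu=\mathrm{const}\cdot\cos\varphi\,\rd r\,\rd\varphi$. For a sequence $\omega=(\omega_k)_{k\ge0}$ of admissible centerings, put $\cF_n=F_{\omega_{n-1}}\circ\dots\circ F_{\omega_0}$. The left shift on sequences is $\sigma$.

\section{Main results}\label{sec:results}

Let $\Omega_0$ be a Borel set of admissible centerings. An \emph{observable} is a bounded Borel function $\bff:\Omega_0\times\cM\to\bR^d$ such that $\int\bff(\bfc,x)\,\rd\mu(x)=0$ and, for some $C_\bff,\alpha>0$,
\[
|\bff(\bfc,x)-\bff(\bfc,y)|\le C_\bff\,d(x,y)^\alpha
\]
whenever $x,y$ lie in one component of $\cM\setminus\cS_\bfc$. For a sequence $\omega$ in $\Omega_0$, write
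\[
\bfA_k=\bff(\omega_k,\cF_k(x)),\qquad \bfS_{a,b}=\sum_{a\le k<b}\bfA_k,\qquad \bfS_n=\bfS_{0,n},\qquad \bfV_{a,b}=\int\bfS_{a,b}\otimes\bfS_{a,b}\,\rd\mu .
\]
Let $\bP$ be the law of $\omega$, with expectation $\bE$, and let $\rP=\bP\otimes\mu$. Denote by $\fF_a^b$ the sigma-algebra generated by $\omega_a,\dots,\omega_b$. Let $\rho(k)$ be the supremum over $n$ of the maximal correlation between $L^2(\fF_0^n)$ and $L^2(\fF_{n+k}^\infty)$. We use three assumptions.

\medskip
\noindent{\bf(A1)} {\it There are $B,c>0$ such that $\rho(k)\le Be^{-ck}$ for all $k$.}

\medskip
\noindent{\bf(A2)} {\it There are a matrix $\bfSigma^2$ and a constant $C$ such that $\|\bE\bfV_{a,a+n}-n\bfSigma^2\|\le C\log(n+1)$ for all $a\ge0$ and $n\ge1$.}

\medskip
\noindent{\bf(A3)} {\it There is a constant $C$ such that, for every $r\ge0$ and every finite collection of bounded, centered, $\fF_k^{k+r}$-measurable real random variables $g_k$,
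\[
\bE\exp\Bigl(\sum_kg_k\Bigr)\le\exp\Bigl(C(r+1)^2\sum_k\|g_k\|_\infty^2\Bigr).
\]}

Assumption (A1) is the mixing assumption of \cite{S}. The second assumption there, a quantitative form of asymptotic mean stationarity, implies our (A2); this is shown in \cite[Section 5.5]{S}, with a formula for $\bfSigma^2$. In particular, (A2) holds whenever $\bP$ is stationary. The Hoeffding inequality (A3) holds for independent and $M$-dependent sequences, and for Markov chains, stationary or not, with $\rho(k_0)<1$ for some $k_0$; see Lemma~\ref{lem:examples}.

\begin{thm}\label{thm:main}
For all sufficiently small $\ve>0$ the following holds.

\medskip
\noindent-- \textbf{Assumptions:} Let $\bff$ be an observable with values in $\bR^d$, $d\ge1$. Assume {\bf(A2)}, with $\bfSigma^2$ possibly degenerate, and one of {\bf(A1)} and {\bf(A3)}. Set
\[
e_n=\log n\,\sqrt{\log\log n}\quad\text{under {\bf(A1)}},\qquad e_n=\log n\quad\text{under {\bf(A3)}}.
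\]

\noindent-- \textbf{Consequences:} There is a constant $K$ with the following properties.
\begin{enumerate}
\item For $\bP$-almost every $\omega$, a point $x$ with law $\mu$ can be coupled with independent centered normal vectors $\bfB_k$ of covariance $\bfSigma^2$ so that
\begin{equation}\label{eq:main}
\limsup_{n\to\infty}\frac1{e_n}\Bigl|\bfS_n-\sum_{k<n}\bfB_k\Bigr|\le K\qquad\text{almost surely.}
\end{equation}
\item A pair $(\omega,x)$ with law $\rP$ can be coupled with such a sequence $(\bfB_k)$ so that \eqref{eq:main} holds and $(\bfB_k)$ is independent of $\omega$.
\end{enumerate}
\end{thm}

Item (2) sharpens the invariance principle of \cite[Theorem 1]{S}, and item (1) is its quenched form. From now on $\ve$ is as in Theorem~\ref{thm:main}. Neither rate can be lowered.

\begin{thm}\label{thm:sharp}
Let $\bfB_k$ be independent centered normal vectors of covariance $\bfSigma^2$, coupled in any way with $(\bfA_k)$.
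\begin{enumerate}
\item If $\bfSigma^2\ne0$, then $\limsup_n|\bfS_n-\sum_{k<n}\bfB_k|/\log n>0$ almost surely.
\item There are a stationary $\bP$ satisfying {\bf(A1)} and a scalar observable such that, whenever $(\omega,x)$ has law $\rP$,
\[
\limsup_{n\to\infty}\frac{|\bfS_n-\sum_{k<n}\bfB_k|}{\log n\sqrt{\log\log n}}>0\qquad\text{almost surely.}
\]
\end{enumerate}
\end{thm}

If the covariance grows linearly, the centerings need not be random at all. Inequalities between symmetric matrices and numbers refer to eigenvalues.

\begin{thm}\label{thm:seq}
Let $\bff$ be an observable and $\omega$ any sequence. Suppose that, for some $\kappa>0$, we have $\bfV_{a,b}\ge\kappa(b-a)$ whenever $b-a\ge\kappa^{-1}\log(b+1)$. Then a point with law $\mu$ can be coupled with independent centered normal vectors $\bfB_k$ so that $\bfS_n-\sum_{k<n}\bfB_k=O(\log n)$ almost surely, and $\sum_{k<n}\Cov(\bfB_k)=\bfV_{0,n}+O(\log n)$.
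\end{thm}

The proof also covers general tables with fixed scatterers.

\begin{thm}\label{thm:fixed}
Let $F$ be the collision map of a Sinai billiard on the two-torus with finite horizon and disjoint $C^3$ scatterers of positive curvature, and let $\mu$ be its smooth invariant measure. Let $\Omega_0$ be a standard Borel space, and take $F_\bfc=F$ for all $\bfc\in\Omega_0$ in the definitions above. Then Theorems~\ref{thm:main}, \ref{thm:sharp}(1) and~\ref{thm:seq} hold. In particular, every centered, piecewise H\"older, $\bR^d$-valued observable satisfies the almost sure invariance principle with error $O(\log n)$.
\end{thm}

Thus the position at the $n$th collision in a periodic Lorentz gas with finite horizon stays within $O(\log n)$ of a planar Brownian motion. We do not treat the wider class of dynamically H\"older observables allowed in \cite[Theorem 4]{S}.

Let us describe the method. We fix $\omega$ and cut time into blocks of roughly logarithmic length. Near the origin, the moment generating function of the sum factorizes over the blocks, up to exponentially small errors. Each factor is almost the generating function of a smooth probability density. The central step, Lemma~\ref{lem:sweep}, replaces the blocks by independent vectors with these densities, one at a time and \emph{from the last block to the first}. A block already replaced smooths its neighbor, so that the neighbor can be replaced without changing the sum of the two. Each point of the path therefore moves only twice, and errors do not accumulate. The smooth vectors are then coupled with normal ones by a dyadic scheme. We absorb the fluctuations of $\bfV_{a,b}$ in $\omega$ at each dyadic scale; a time change of the Brownian motion would cost $n^{1/4}$.

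Several ingredients are borrowed. The reduction to observables of the future is Sinai's \cite{Sinai}. Lemma~\ref{lem:twist} is a sequential perturbation argument of a familiar kind; compare \cite{HK,DL}. Replacing summands one at a time goes back to Lindeberg, and smoothing with a compactly supported Fourier transform is used in \cite{G}. The dyadic scheme is that of \cite{KMT}; for smooth, almost Gaussian vectors it was studied in \cite{GZ}.

\section{Preliminaries}\label{sec:prelim}

We extend $\omega$ to negative times by $\omega_k=\omega_0$, so that $\cF_k$ is defined for all $k\in\bZ$. Constants $C,c>0$ may change from line to line. They may depend on the table and on $\bff$, but never on $\omega$ or on a time index. We use freely that two laws at total variation distance $t$ can be coupled to agree with probability at least $1-t$, and that couplings with a common marginal can be glued.

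\subsection{Itineraries}
We recall the following from \cite[Sections 4.1--4.2]{S}; see \cite[Chapter 4]{CM} for fixed scatterers. The set $\cS_\bfc$ consists of finitely many decreasing curves, each of which continues within $\cS_\bfc$ to a decreasing path with both ends on $\partial\cM$. Tangent vectors with slope in $[0,\infty]$ are mapped into a common family of unstable cones. In these cones, any composition of $n$ admissible maps expands by at least $c\Lambda^n$, where $\Lambda>1$.

The \emph{symbol} of $x$ at time $k$ is the component of $\cM\setminus\cS_{\omega_k}$ containing $\cF_k(x)$. There are finitely many symbols at each time.

\begin{lem}\label{lem:cyl}
If $x$ and $y$ have the same symbols at times $k-r,\dots,k+r$, then the distance between $\cF_k(x)$ and $\cF_k(y)$ is at most $C\Lambda^{-r}$.
\end{lem}

\begin{proof}
By convexity, the segment $W$ joining the two points lies in $\cM$. Suppose its slope is in $[0,\infty]$. A nondecreasing curve whose ends lie in one component of $\cM\setminus\cS_\bfc$ does not meet $\cS_\bfc$, since a decreasing path through an intersection point would separate the ends. By induction, the first $r$ images of $W$ are connected unstable curves. Being monotone, they have bounded length. The first step shrinks lengths by at most a constant factor. Indeed, a free flight of length $\tau\ge\tau_{\min}$ from a wall of curvature $\kappa_0$ gives
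\[
\cos\varphi_1\,|\rd r_1|=(\cos\varphi_0+\tau\kappa_0)|\rd r_0|+\tau|\rd\varphi_0|,
\]
and $\cos\varphi_0+\tau\kappa_0\ge c$ on every wall. Hence $|W|\le C\Lambda^{-r}$. For a negative slope, reverse time.
\end{proof}

\subsection{Growth and coupling}
We use the language of \cite[Section 4]{SYZ}. A \emph{family} $\cG$ at time $k$ is a countable collection of absolutely continuous measures $\nu_i$ on homogeneous unstable curves $W_i$ of uniformly bounded curvature, with finite total mass $|\cG|$. We also write $\cG$ for the measure $\sum\nu_i$. Its image at time $k+n$ is obtained by applying $F_{\omega_{k+n-1}}\circ\dots\circ F_{\omega_k}$ and cutting the curves into homogeneous components. Each such component comes from points with the same symbols at times $k,\dots,k+n-1$.

A family is \emph{regular} if the logarithms of its densities are dynamically H\"older continuous, with the uniform constants fixed in \cite{SYZ}. This is a condition on each curve separately. The family is \emph{proper} if, in addition,
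\[
\cZ(\cG)=\sum_i\frac{\nu_i(W_i)}{|W_i|}\le C_{\rm p}|\cG|.
\]
We say that $\cG$ has \emph{delay} $r$ if its images at all times $k+n$, $n\ge r$, are proper. The next two facts hold for small $\ve$, with constants independent of $\omega$ and $k$.

\medskip
\noindent{\bf(B1) Growth.} {\it The image $\cG_n$ of a regular family after $n$ steps is regular, and
\[
\cZ(\cG_n)\le\tfrac12C_{\rm p}\bigl(|\cG|+\vartheta^n\cZ(\cG)\bigr),\qquad\vartheta<1.
\]
The measure $\mu$ is a mixture of regular probability measures on single curves $W$, and the mean of $|W|^{-1}$ in this mixture is at most $C_{\rm p}$.}

\medskip
\noindent{\bf(B2) Coupling and recovery.} {\it There are $n_0\ge1$ and $\zeta,\lambda\in(0,1)$ as follows. If $\cG^1,\cG^2$ are proper families of unit mass at time $k$, their images at time $k+n_0$ split, as measures, into
\[
\bar\nu^i+\sum_{r\ge0}\cG^{i,r},\qquad i=1,2.
\]
The measures $\bar\nu^1,\bar\nu^2$ have mass $\zeta$ and can be coupled so that paired points lie on the same homogeneous local stable manifold. Each $\cG^{i,r}$ is a family with delay $r$ and mass at most $C\lambda^r$.}

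\medskip
Fact (B1) is in \cite[Section 4]{SYZ}. Fact (B2) records one round of the construction in \cite[Sections 5--7]{SYZ}. There $\bar\nu^i$ is the part coupled on the magnet. The rest consists of a part that recovers in bounded time and of the gaps of the magnet; the gaps of rank $r$ carry exponentially small mass and recover in time $O(r)$. That this theory applies to the maps $F_\bfc$ is established in \cite[Section 4]{S}; see also \cite[Section 5.2]{S}. For fixed scatterers, see \cite{C} and \cite[Chapters 5 and 7]{CM}.

\subsection{Two general tools}
Let $h$ be smooth and supported in the unit ball of $\bR^d$. Integration by parts shows that its inverse Fourier transform satisfies
\begin{equation}\label{eq:fourier}
|\check h(x)|\le C\|h\|_{C^{d+1}}(1+|x|)^{-d-1},\qquad \|\check h\|_{L^1}\le C\|h\|_{C^{d+1}}.
\end{equation}
The second tool is the well-known synchronous coupling of Langevin diffusions.

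\begin{lem}\label{lem:langevin}
Let $w$ have density proportional to $e^{-|w|^2/2+\Phi(w)}$ on $\bR^d$, where $\Phi$ is smooth with bounded first and second derivatives. Then $w$ can be coupled with a standard normal vector $g$ so that $\rE e^{t|w-g|}\le\rE e^{t|\nabla\Phi(w)|}$ for all $t>0$.
\end{lem}

\begin{proof}
The law of $w$ is invariant for $\rd w_s=(-w_s+\nabla\Phi(w_s))\,\rd s+\sqrt2\,\rd W_s$. A stationary solution on $(-\infty,0]$ satisfies $w_0=g+\int_{-\infty}^0e^s\nabla\Phi(w_s)\,\rd s$, where $g=\sqrt2\int_{-\infty}^0e^s\,\rd W_s$ is standard normal. Apply Jensen's inequality.
\end{proof}

\section{The proof}\label{sec:proof}

In Sections~\ref{sec:space}--\ref{sec:dyadic} the sequence $\omega$ is fixed and arbitrary. We first study generating functions, and then prove a finite-time approximation, Proposition~\ref{prop:finite}. Randomness of $\omega$ enters in Section~\ref{sec:cov}. The upper bounds are completed in Section~\ref{sec:end}, and the lower bounds are proved in Section~\ref{sec:lower}.

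\subsection{A space of measures}\label{sec:space}
Put $\theta=\Lambda^{-\alpha}$, and let $\gamma>0$ be small, with $\theta e^{2\gamma}<1$. Let $X_k$ be the space of all sequences of symbols indexed by the times $k,k+1,\dots$. A family at time $k$ induces a measure on $X_k$, and so does $\mu$; we keep the same names for these measures. Let $\cL$ be the push-forward under the map $X_k\to X_{k+1}$ that deletes the first symbol. Then $\cL\mu=\mu$.

For a bounded measurable function $g$ and a complex measure $\nu$ on $X_k$, set
\[
[g]_k=\sup e^{-\gamma r}|\cG(g)|,\qquad \|\nu\|_k=\sup_{[g]_k\le1}|\nu(g)|.
\]
The first supremum is over $r\ge0$ and families $\cG$ at time $k$ with unit mass and delay $r$. Since $[g]_k\le\|g\|_\infty$, the norm $\|\cdot\|_k$ dominates total variation. It is also lower semicontinuous in total variation, so the measures of finite norm form a Banach space $\cB_k$. A family with delay $r$ has norm at most $e^{\gamma r}|\cG|$. We usually omit the index on the norm.

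\begin{lem}\label{lem:gap}
If $\gamma$ is small enough, then $\|\mu\|\le C$ and, for all $\nu\in\cB_k$ and $n\ge0$,
\begin{gather}
\sum_Q\|1_Q\nu\|\le Ce^{\gamma n}\|\nu\|,\qquad \sum_Q\|\cL^n(1_Q\nu)\|\le C\|\nu\|,\label{eq:cyl}\\
\|\cL^n\nu-\nu(1)\mu\|\le Ce^{-\gamma n}\|\nu\|.\label{eq:gap}
\end{gather}
Here $Q$ runs over the cylinders that fix the symbols at times $k,\dots,k+n-1$.
\end{lem}

\begin{proof}
By (B1), a regular family has delay at most $C_0(1+\log^+(\cZ(\cG)/|\cG|))$. If $\gamma C_0\le1$, this delay $r$ satisfies
\begin{equation}\label{eq:delay}
e^{\gamma r}|\cG|\le e\,(|\cG|+\cZ(\cG)).
\end{equation}
Thus $e^{\gamma r}$ has bounded mean over the curves making up $\mu$, and $\|\mu\|\le C$.

It suffices to prove the other bounds when $\nu$ is a family of unit mass and delay $r$, with $e^{\gamma r}$ in place of $\|\nu\|$. For example, that case of the first bound gives $[\sum1_Qg_Q]_k\le Ce^{\gamma n}\max[g_Q]_k$, and the general case follows by duality.

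Put $n'=\max(n,r)$. The image of $\nu$ at time $k+n'$ is proper, and the cylinders $Q$ divide its curves into regular subfamilies $\cG_Q$. By \eqref{eq:delay},
\[
\|1_Q\nu\|\le Ce^{\gamma n'}(|\cG_Q|+\cZ(\cG_Q)),\qquad \|\cL^n(1_Q\nu)\|\le Ce^{\gamma(n'-n)}(|\cG_Q|+\cZ(\cG_Q)).
\]
Summing over $Q$ gives \eqref{eq:cyl}.

Points on one local stable manifold have the same future symbols, so $\bar\nu^1$ and $\bar\nu^2$ in (B2) induce the same measure on $X_{k+n_0}$. Pair the remainders independently, and give each pair the larger of its two delays. For proper families $\nu,\nu'$ of unit mass we obtain
\[
\cL^{n_0}(\nu-\nu')=\sum_sp_s(\nu_s-\nu_s'),\qquad \sum_sp_s=1-\zeta,\qquad 0\le p_s\le C\lambda^s,
\]
where $\nu_s,\nu'_s$ have unit mass and delay $s$. Choose $\gamma$ so small that these conditions force $\sum p_se^{\gamma(n_0+s)}\le1$. We claim that any two families of unit mass and delay $r$ satisfy
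\[
\|\cL^n(\nu-\nu')\|\le2e^{\gamma(n_0+r-n)}.
\]
For $n\le n_0+r$ this follows from the triangle inequality. For larger $n$, wait $r$ steps, decompose as above, and use induction on $n$. The resulting bound is $\sum_s2p_se^{\gamma(n_0+s-(n-n_0-r))}$, which proves the claim. Averaging $\nu'$ over the curves making up $\mu$ gives \eqref{eq:gap}.
\end{proof}

The lemma has two consequences. Multiplication by a function $g$ of the first $n$ symbols has norm at most $Ce^{\gamma n}\|g\|_\infty$ on $\cB_k$. Also, the symbols are exponentially $\beta$-mixing:
\begin{equation}\label{eq:beta}
\sum_Q\|\cL^{n+l}(1_Q\mu)-\mu(Q)\mu\|_{\rm TV}\le Ce^{-\gamma l}.
\end{equation}

\subsection{Generating function bounds}
Let $\bfA_{k,r}$ be the conditional expectation of $\bfA_k$, under $\mu$, given the symbols at times $k-r,\dots,k+r$. Put $\bfA_{k,-1}=0$ and $D_{k,r}=\bfA_{k,r}-\bfA_{k,r-1}$, with $D_{k,r}=0$ on words of measure zero. These functions are centered, and Lemma~\ref{lem:cyl} gives
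\begin{equation}\label{eq:approx}
\|\bfA_k-\bfA_{k,r}\|_\infty+\|D_{k,r}\|_\infty\le C\theta^r .
\end{equation}
Define
\[
u_k=\sum_{r\ge0}D_{k+r,r},\qquad U_{a,b}=\sum_{a\le k<b}u_k.
\]
The $r$th term of $u_k$ depends on the symbols at times $k,\dots,k+2r$. Since $\theta e^{2\gamma}<1$, multiplication by a component of $u_k$ is a uniformly bounded operator on $\cB_k$.

For each $r$, the difference $U_{a,b}-\bfS_{a,b}$ contains at most $2r$ terms $\pm D_{k,r}$. Moreover, \eqref{eq:beta} gives $\|\mu(D_{k,r}\otimes D_{k',r'})\|\le C(\theta e^\gamma)^{r+r'}e^{-\gamma|k-k'|}$. Summing these bounds, we get
\begin{equation}\label{eq:cov}
\begin{gathered}
\|U_{a,b}-\bfS_{a,b}\|_\infty\le C,\qquad \|\mu(\bfA_k\otimes\bfA_{k'})\|\le Ce^{-\gamma|k-k'|},\\
\Cov_\mu(U_{a,b})=\bfV_{a,b}+O(1),\qquad \bfV_{0,b}=\bfV_{0,a}+\bfV_{a,b}+O(1).
\end{gathered}
\end{equation}

\begin{lem}\label{lem:twist}
There is $\delta>0$ such that $\mu(e^{z\cdot U_{0,n}})=e^{\psi_{0,n}(z)}$ for $z\in\bC^d$, $|z|<\delta$, where $\psi_{0,n}$ is analytic and vanishes at $0$. The functions $\psi_{a,b}=\psi_{0,b}-\psi_{0,a}$ satisfy $|\psi_{a,b}|\le C(b-a)$. For $a,m\ge0$ and $\nu\in\cB_a$,
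\begin{equation}\label{eq:factor}
\bigl|\nu(e^{z\cdot U_{a,a+2m}})-\nu(e^{z\cdot U_{a,a+m}})\,e^{\psi_{a+m,a+2m}(z)}\bigr|\le Ce^{-cm}\|\nu\|.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:gap}, the norm $|\nu|_*=|\nu(1)|+\sup_ne^{\gamma n}\|\cL^n\nu-\nu(1)\mu\|$ is uniformly equivalent to $\|\nu\|$. In this norm $\cL$ has norm one, and it contracts measures of zero mass by $e^{-\gamma}$. The operators $\cL_{k,z}\nu=\cL(e^{z\cdot u_k}\nu)$ are analytic in $z$, and $|\cL_{k,z}-\cL|_*\le C_1|z|$ for $|z|\le1$.

Set $h_0=\mu$, $\lambda_k=(\cL_{k,z}h_k)(1)$ and $h_{k+1}=\cL_{k,z}h_k/\lambda_k$. If $|h_k-\mu|_*\le1$, then
\[
|\lambda_k-1|\le2C_1|z|\le\tfrac12,\qquad |h_{k+1}-\mu|_*\le\frac{e^{-\gamma}+4C_1|z|}{1-2C_1|z|}\le1,
\]
provided $\delta$ is small. So these bounds hold for all $k$, and we take $\psi_{0,n}=\sum_{k<n}\log\lambda_k$.

Let $\nu_a=\nu$, $\nu_{k+1}=\cL_{k,z}\nu_k$ and $w_k=\nu_k-\nu_k(1)h_k$. Then $w_k(1)=0$ and
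\[
w_{k+1}=\cL_{k,z}w_k-(\cL_{k,z}w_k)(1)\,h_{k+1}.
\]
Hence $|w_{k+1}|_*\le(e^{-\gamma}+3C_1\delta)|w_k|_*$. The difference in \eqref{eq:factor} is the mass of $\cL_{a+2m-1,z}\cdots\cL_{a+m,z}w_{a+m}$. Its modulus is at most $C(1+C_1\delta)^m(e^{-\gamma}+3C_1\delta)^m\|\nu\|$, which suffices for small $\delta$.
\end{proof}

The function $\psi_{a,b}$ is real on real vectors. Its gradient at $0$ vanishes, and its Hessian at $0$ is $\bfV_{a,b}+O(1)$ by \eqref{eq:cov}. After decreasing $\delta$, Cauchy's estimates bound its derivatives of each fixed order by $C(b-a)$. Applying this to $\sigma^a\omega$ gives
\begin{equation}\label{eq:mgf}
\log\mu(e^{z\cdot\bfS_{a,b}})=\tfrac12z\cdot\bfV_{a,b}z+O\bigl(1+(b-a)|z|^3\bigr),\qquad z\in\bR^d,\ |z|<\delta .
\end{equation}

\subsection{Smooth densities for blocks}
Let $N=2^J$, and divide $[0,Nm)$ into $N$ blocks of length $m$. For an interval of blocks $I=\{i+1,\dots,j\}$, write
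\[
L_I=m|I|,\qquad \bfV_I=\bfV_{im,jm},\qquad \psi_I=\psi_{im,jm},\qquad H_I=\nabla^2\psi_I(0).
\]
We abbreviate the index $\{j\}$ to $j$. Both $\psi_I$ and $H_I$ are additive in $I$, and $H_I=\bfV_I+O(1)$. A sum over $I\ni j$ runs over the dyadic intervals of $\{1,\dots,N\}$ containing $j$.

\begin{prop}\label{prop:finite}
For every $\kappa>0$ there is $K_0$ such that the following holds for every $\omega$. Let $J\ge1$ and $K_0J\le m\le N$. Suppose that $\bfV_j\ge\kappa m$ for all $j$, and let $\bar H_j$ be symmetric matrices with $\kappa m\le\bar H_j\le\kappa^{-1}m$. Put $\bar H_I=\sum_{j\in I}\bar H_j$ and
\[
\Delta=\max_j\sum_{I\ni j}\frac{\|\bfV_I-\bar H_I\|^2}{L_I}.
\]
Then a point with law $\mu$ can be coupled with independent centered normal vectors $\bfB_k$, of covariance $\bar H_j/m$ in block $j$, so that with probability at least $1-K_0/N$,
\[
\max_{n\le Nm}\Bigl|\bfS_n-\sum_{k<n}\bfB_k\Bigr|\le K_0\sqrt{J(m+\Delta)}.
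\]
\end{prop}

The proof occupies this subsection and the next two. Constants may now depend on $\kappa$. By taking $K_0$ large we may assume that $m$ is large, that $cL_I\le H_I\le CL_I$, and that each error term $e^{-cm}$ below is at most $N^{-3}$.

By Taylor's formula there is $\delta_1\in(0,\delta/8)$ such that every $\psi_I$ is convex on the real ball of radius $2\delta_1$, and
\begin{equation}\label{eq:decay}
\operatorname{Re}\psi_I(y+\imag t)\le\psi_I(y)-cL_I|t|^2,\qquad y,t\in\bR^d,\quad |y|,|t|\le2\delta_1.
\end{equation}
Fix a smooth even function $\chi:\bR^d\to[0,1]$ equal to $1$ for $|t|\le\delta_1$ and to $0$ for $|t|\ge2\delta_1$. Define
\[
q_I(x)=(2\pi)^{-d}\int\chi(t)\,e^{\psi_I(\imag t)-\imag t\cdot x}\,\rd t .
\]
This function is real and has integral one, but it need not be positive.

\begin{lem}\label{lem:density}
For every small $\eta>0$ and all large $m$ there are probability densities
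\[
p_I(x)=\exp\bigl(-\tfrac12x\cdot H_I^{-1}x+v_I(x)\bigr),
\]
where $v_I$ is smooth with bounded first and second derivatives, such that, with $L=L_I$:
\begin{enumerate}
\item[(a)] $|\nabla v_I(x)|\le C_2L^{-1}\bigl(1+\min(|x|^2/L,\eta|x|)\bigr)$, with $C_2$ independent of $\eta$;
\item[(b)] $\int e^{c|x|^2/L}p_I(x)\,\rd x\le C$;
\item[(c)] $\|p_I-q_I\|_{L^1}\le Ce^{-cL}$;
\item[(d)] $\|p_I-p_{I'}*p_{I''}\|_{L^1}\le Ce^{-cL}$ if $I',I''$ are the two halves of $I$.
\end{enumerate}
\end{lem}

\begin{proof}
We omit the index $I$. For real $y$ with $|y|\le\delta_1$, put
\[
q^y(x)=(2\pi)^{-d}\int\chi(t)\,e^{\psi(y+\imag t)-(y+\imag t)\cdot x}\,\rd t.
\]
Differentiate $q^{sy}(x)$ in $s\in[0,1]$. By analyticity and integration by parts, this replaces $\chi$ with $\imag y\cdot\nabla\chi$, which vanishes for $|t|<\delta_1$. If $\psi(y)-y\cdot x\le0$, then convexity gives the same inequality for $sy$. In that case \eqref{eq:decay} yields
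\begin{equation}\label{eq:shift}
|q^y(x)-q(x)|+|\nabla q^y(x)-\nabla q(x)|\le Ce^{-c_1L},
\end{equation}
with $c_1$ independent of $\eta$. The gradients are taken in $x$ at fixed $y$.

Let $|x|\le\eta L$. The inverse function theorem, applied to $\nabla\psi/L$, gives a solution $y=H^{-1}x+O(|x|^2/L^2)$ of $\nabla\psi(y)=x$. It satisfies $-C\eta^2L\le\psi(y)-y\cdot x\le0$. By Taylor's formula and \eqref{eq:decay},
\[
e^{\psi(y+\imag t)-\psi(y)-\imag t\cdot x}=e^{-t\cdot\nabla^2\psi(y)t/2}+O\bigl(L|t|^3e^{-cL|t|^2}\bigr).
\]
The integral of this against $\chi(t)$ is comparable to $L^{-d/2}$. Its integral against $t\chi(t)$ is $O(L^{-d/2-1})$, since the main term is even. For small $\eta$ the error in \eqref{eq:shift} is negligible in comparison, even after division by $e^{\psi(y)-y\cdot x}$. Thus $q(x)>0$ and $\nabla\log q(x)=-y+O(1/L)$. The function $v(x)=\log q(x)+\frac12x\cdot H^{-1}x$ therefore satisfies
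\begin{equation}\label{eq:score}
|\nabla v(x)|\le CL^{-1}(1+|x|^2/L),\qquad |x|\le\eta L,
\end{equation}
with $C$ independent of $\eta$.

For $|x|\ge\eta L/2$, take $y$ to be a small multiple of $\eta x/|x|$. Then $\psi(y)-y\cdot x\le-c\eta^2L$, so $|q(x)|\le Ce^{-cL}$ by \eqref{eq:shift}. Also $|q(x)|\le CL^{d+1}|x|^{-d-1}$ by \eqref{eq:fourier}. Use the first bound up to radius $e^{c'L}$, with $c'$ small, and the second beyond it. This gives $\int_{|x|\ge\eta L/2}|q|\le Ce^{-cL}$.

Let $\pi$ be a smooth radial $1$-Lipschitz map of $\bR^d$ into the ball of radius $\eta L$, with bounded second derivatives, which is the identity for $|x|\le\eta L/2$. The function $\exp(-\frac12x\cdot H^{-1}x+v(\pi x))$ equals $q$ on the smaller ball. By \eqref{eq:score} and $v(0)\le C$, its integral outside that ball is at most $CL^{d/2}e^{-c\eta^2L+C\eta^3L}$, with constants independent of $\eta$. This is exponentially small if $\eta$ is small. Normalizing the function gives $p$ and proves (c). Property (a) follows from \eqref{eq:score}. It implies $|v_I(x)-v_I(0)|\le C_2(|x|+\eta|x|^2)/L$, which gives (b).

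Finally, the Fourier transform of $q_I-q_{I'}*q_{I''}$ is $\chi(1-\chi)e^{\psi_I(\imag t)}$. Its $C^{d+1}$ norm is at most $Ce^{-cL}$ by \eqref{eq:decay}. Now (d) follows from \eqref{eq:fourier} and (c).
\end{proof}

\subsection{Passing to independent blocks}
Markov's inequality and \eqref{eq:mgf}, with $|z|=\sqrt{J/m}$, give
\begin{equation}\label{eq:short}
\mu\bigl(|\bfS_{a,b}|>C\sqrt{Jm}\bigr)\le CN^{-3},\qquad b-a\le m.
\end{equation}
By Lemma~\ref{lem:density}(b), a vector with density $p_j$ obeys the same bound.

\begin{lem}\label{lem:sweep}
A point with law $\mu$ can be coupled with independent vectors $\xi_1,\dots,\xi_N$, of densities $p_1,\dots,p_N$, so that $\max_j|\bfS_{jm}-\xi_1-\dots-\xi_j|\le C\sqrt{Jm}$ with probability at least $1-C/N$.
\end{lem}

\begin{proof}
Write $U_{0,n}=T_n+R_n$, where $T_n$ collects the terms $D_{k+r,r}$ with $k\ge0$ and $k+2r<n$. Then $T_n$ depends only on the symbols at times $0,\dots,n-1$. For each $r$, the remainder $R_n$ contains at most $2r$ terms. Once the symbols before time $n$ are fixed, these terms depend only on the next $2r$ symbols. Hence $R_n$ is uniformly bounded, and, with those earlier symbols fixed, it is a uniformly bounded multiplier on $\cB_n$.

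Set $p_{N+1}=p_N$, $q_{N+1}=q_N$ and $\psi_{N+1}=\psi_N$. Let $\xi_1,\dots,\xi_{N+1}$ be independent of each other and of the orbit, with densities $p_j$. For $1\le j\le N$, define a random path $Y^j=(Y^j_i)_{0\le i\le N+1}$ by
\[
Y^j_i=T_{im}\quad(i<j),\qquad Y_i^j=U_{0,jm}+\xi_{j+1}+\dots+\xi_i\quad(i\ge j).
\]
We claim that, for $1\le j<N$, the laws of $Y^j$ and $Y^{j+1}$ are within $Ce^{-cm}$ in total variation \emph{once the coordinates $j$ and $j+1$ are deleted}.

Put $a=(j-1)m$, and let $Q$ be a cylinder fixing the symbols at times $0,\dots,a-1$. It determines the coordinates $i<j$, which are the same for both paths. The increments after coordinate $j+2$ are independent of all earlier coordinates and have the same law for both paths. So it suffices to compare the distributions, under $1_Q\mu$, of
\[
U_{0,(j+1)m}-T_a+\xi_{j+2}\qquad\text{and}\qquad U_{0,jm}-T_a+\xi_{j+1}+\xi_{j+2}.
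\]
Let $c_Q=\|\cL^a(1_Q\mu)\|$. Then $\mu(Q)\le c_Q$, and $\sum_Qc_Q\le C$ by \eqref{eq:cyl}. Put $\phi_i(z)=\int_Qe^{z\cdot(U_{0,im}-T_a)}\,\rd\mu$. Applying \eqref{eq:factor} to $\nu=e^{z\cdot R_a}\cL^a(1_Q\mu)$ gives
\[
|\phi_{j+1}(z)-\phi_j(z)e^{\psi_{j+1}(z)}|\le Ce^{-cm}c_Q,\qquad |z|<\delta.
\]
Replace $p_{j+1},p_{j+2}$ with $q_{j+1},q_{j+2}$. By Lemma~\ref{lem:density}(c) this costs at most $Ce^{-cm}\mu(Q)$. The Fourier transform of the difference of the two distributions is then
\[
\chi\,e^{\psi_{j+2}}\bigl(\phi_{j+1}-\phi_je^{\psi_{j+1}}\bigr)+\chi(1-\chi)\,e^{\psi_{j+1}+\psi_{j+2}}\phi_j,
\]
with the analytic functions evaluated at $\imag t$. Both terms have $C^{d+1}$ norm at most $Cm^{d+1}e^{-cm}c_Q$. For the first, use Cauchy's estimates. For the second, use \eqref{eq:decay} and $|U_{0,jm}-T_a|\le Cm$. Applying \eqref{eq:fourier} and summing over $Q$ proves the claim.

Start from $Y^N$ and the orbit that defines it, and glue on copies of $Y^{N-1},\dots,Y^1$ in turn. By the claim, outside an event of probability $CNe^{-cm}$, we can arrange that $Y_i^{j+1}=Y^j_i$ for all $j$ and all $i\notin\{j,j+1\}$. By \eqref{eq:short}, outside a further event of probability $C/N$, all increments of all the paths are at most $C\sqrt{Jm}$. Since $Y^{j+1}$ and $Y^j$ agree at $j-1$, they differ by at most $C\sqrt{Jm}$ at $j$ and at $j+1$. Each coordinate changes at most twice along the chain. Therefore $\max_i|Y^N_i-Y^1_i|\le C\sqrt{Jm}$.

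Now $Y^N_i=\bfS_{im}+O(1)$ for $i\le N$, and the increments of $Y^1$ after the first are independent with densities $p_2,p_3,\dots$. Replacing the first increment by an independent $\xi_1$ costs another $C\sqrt{Jm}$.
\end{proof}

\subsection{The dyadic construction}\label{sec:dyadic}
We now complete the proof of Proposition~\ref{prop:finite}. Construct vectors $Z_I$, for dyadic $I$, from the top down. The vector of the full interval has its density $p_I$. Given $Z_I=s$, draw the vector $Z_{I'}$ of the left half with density proportional to $p_{I'}(x)p_{I''}(s-x)$, and put $Z_{I''}=s-Z_{I'}$. If $Z_I$ had density $p_{I'}*p_{I''}$, the two halves would be independent with densities $p_{I'}$ and $p_{I''}$. So Lemma~\ref{lem:density}(d) and induction give the following.

\medskip
\noindent$(*)$ {\it For any partition of $\{1,\dots,N\}$ into dyadic intervals, the joint law of their vectors $Z_I$ is within $CNe^{-cm}$ in total variation of the product of the $p_I$.}

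\medskip
In particular, we may take $Z_j=\xi_j$ for all $j$, outside an event of probability $C/N$.

\smallskip
\emph{One splitting.} Put $L=L_I$, $y_I=Z_I/\sqrt L$, and
\[
P_I=H_{I'}H_I^{-1},\qquad M_I=(H_{I'}^{-1}+H_{I''}^{-1})^{-1/2}.
\]
Write $Z_{I'}=P_IZ_I+M_Iw_I$. Given $Z_I$, the vector $w_I$ has density proportional to $e^{-|w|^2/2+\Phi(w)}$, where $\Phi(w)=v_{I'}(x)+v_{I''}(Z_I-x)$ at $x=P_IZ_I+M_Iw$. If $\eta$ is fixed small enough, Lemma~\ref{lem:density}(a) gives
\[
\sqrt L\,|\nabla\Phi(w)|\le C(1+|w|^2+|y_I|^2),\qquad |\nabla\Phi(w)|\le C+\tfrac14(|w|+|y_I|).
\]
The second bound implies $\rE(e^{|w_I|^2/8}\mid Z_I)\le Ce^{C|y_I|^2}$. Generate $w_I$ together with a standard normal vector $g_I$ as in Lemma~\ref{lem:langevin}, using fresh randomness. By the first bound, $d_I=M_I(w_I-g_I)$ satisfies
\begin{equation}\label{eq:step}
\rE\bigl(e^{c|d_I|}\mid\text{all earlier steps}\bigr)\le Ce^{C|y_I|^2}.
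\end{equation}
The initial draw is treated in the same way, as one extra step with $P=0$, $M=H_{\{1,\dots,N\}}^{1/2}$ and $y=0$. We include it in the sums below, and we omit the undefined terms belonging to singletons. The vectors $g_I$ are independent, because each is standard normal given the earlier steps.

\smallskip
\emph{Sums along a chain.} We claim that, outside an event of probability $C/N$,
\begin{equation}\label{eq:chain}
\sum_{I\ni j}\bigl(|y_I|^2+|g_I|^2+|d_I|\bigr)\le CJ\qquad\text{for all }j.
\end{equation}
Fix $j$. The singleton $\{j\}$ and the siblings of the intervals $I\ni j$ form a partition $\mathcal P$ into $J+1$ dyadic intervals. Each $y_I$, $I\ni j$, is a sum of the vectors $y_{\tilde I}$, $\tilde I\in\mathcal P$, $\tilde I\subset I$, with the geometric weights $(|\tilde I|/|I|)^{1/2}$. By Young's inequality, $\sum_{I\ni j}|y_I|^2\le C\sum_{\mathcal P}|y_{\tilde I}|^2$. Under the product law, Lemma~\ref{lem:density}(b) bounds an exponential moment of the last sum by $C^{J+1}$. By $(*)$, the sum is therefore at most $CJ$ outside an event of probability $CN^{-2}$. The same holds for $\sum|g_I|^2$. Finally, \eqref{eq:step} shows that $\prod_{I\ni j}C^{-1}e^{c|d_I|-C|y_I|^2}$ has mean at most one. Markov's inequality and a union bound over $j$ prove \eqref{eq:chain}.

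\smallskip
\emph{The normal vectors.} Define $\bar P_I,\bar M_I$ from the matrices $\bar H$ as above, and run the recursion
\[
G_{I'}=\bar P_IG_I+\bar M_Ig_I,\qquad G_{I''}=G_I-G_{I'},
\]
including its initial step. Then $G_1,\dots,G_N$ are independent, centered and normal, with covariances $\bar H_j$. Put
\[
\epsilon_I=Z_{I'}-\bar P_IZ_I-\bar M_Ig_I=d_I+(P_I-\bar P_I)Z_I+(M_I-\bar M_I)g_I,
\]
and $b_I=\|H_{I'}-\bar H_{I'}\|+\|H_{I''}-\bar H_{I''}\|$. After division by $L_I$, the matrices $H$ and $\bar H$ involved lie in a fixed compact set of positive definite matrices. Hence
\[
|\epsilon_I|\le|d_I|+Cb_IL_I^{-1/2}(|y_I|+|g_I|).
\]
By additivity, the discrepancy of one half of $I$ is at most the sum of those of $I$ and of the other half. Thus $\sum_{I\ni j}b_I^2/L_I\le C(1+\Delta)$. By \eqref{eq:chain} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:errors}
\sum_{I\ni j}|\epsilon_I|\le C\bigl(J+\sqrt{J\Delta}\bigr).
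\end{equation}

The differences $E_I=Z_I-G_I$ satisfy
\[
\bar H_{I'}^{-1}E_{I'}=\bar H_I^{-1}E_I+\bar H_{I'}^{-1}\epsilon_I,\qquad \bar H_{I''}^{-1}E_{I''}=\bar H_I^{-1}E_I-\bar H_{I''}^{-1}\epsilon_I .
\]
So $|E_{\tilde I}|\le C\sum_{I\supsetneq\tilde I}(|\tilde I|/|I|)\,|\epsilon_I|$, where the initial step counts as an ancestor of size $N$. The interval $\{1,\dots,j-1\}$ is a disjoint union of left halves of intervals $I\ni j$, at most one of each size. Summing the geometric weights, we get
\[
\Bigl|\sum_{i<j}(Z_i-G_i)\Bigr|\le C\sum_{I\ni j}|\epsilon_I|.
\]
Draw the $\bfB_k$ conditionally on their block sums being $G_j$. Outside an event of probability $C/N$, all partial sums of the $\bfA_k$ and of the $\bfB_k$ from the start of a block to a time within it are at most $C\sqrt{Jm}$. This follows from \eqref{eq:short}, the normal tail bound and $Nm\le N^2$. Together with Lemma~\ref{lem:sweep} and \eqref{eq:errors}, it proves Proposition~\ref{prop:finite}.\qed

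\subsection{Fluctuations of the covariance}\label{sec:cov}
Now $\omega$ is random, and in this subsection and the next the constants may depend on $\bP$. We first verify the examples of (A3), by standard arguments.

\begin{lem}\label{lem:examples}
Assumption {\bf(A3)} holds if $\omega$ has summable uniform mixing coefficients $\phi(k)$. It also holds if $\omega$ is a Markov chain with $\rho(k_0)<1$ for some $k_0$.
\end{lem}

\begin{proof}
In the first case, the $i$th martingale difference of $\sum g_k$ for the filtration $(\fF_0^i)$ is bounded by $2\sum_{i-r\le k\le i}\|g_k\|_\infty+4\sum_{k>i}\phi(k-i)\|g_k\|_\infty$. Apply the inequalities of Young and Azuma.

In the second case, restrict $k$ to a residue class modulo $r+k_0$. The words $(\omega_k,\dots,\omega_{k+r})$ then form a Markov chain whose transition operators $P$ have $L^2$ norm at most $\rho=\rho(k_0)$ on centered functions. Let $g$ be centered with $t=\|g\|_\infty\le1$. For $h=a+h_0$, with $a$ constant and $h_0$ centered,
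\[
\|e^gPh\|_2^2\le(1+Ct^2)a^2+Ct|a|\,\|h_0\|_2+e^{2t}\rho^2\|h_0\|_2^2\le(1+C't^2)\|h\|_2^2.
\]
So $\|e^gP\|\le e^{Ct^2}$, which is also clear for $t>1$. Multiply these bounds, and combine the residue classes by H\"older's inequality.
\end{proof}

Put $\ell(J)=\log J$ under (A1), and $\ell(J)=1$ under (A3).

\begin{lem}\label{lem:conc}
For every $A\ge1$ there is $K$ such that the following holds for $J\ge3$ and $r\le AJ$. If the $g_k$ are as in {\bf(A3)}, are indexed by an interval of length at most $4^J$, and satisfy $\sum\|g_k\|_\infty^2\le1$, then
\[
\bP\Bigl(\sum g_k>K(r+1)\sqrt{J\ell(J)}\Bigr)\le Ke^{-AJ}.
\]
\end{lem}

\begin{proof}
Under (A3) this is Markov's inequality. Assume (A1). The variables $g_k$ in one residue class modulo $r+1$ form a sequence whose mixing coefficients are at most $\rho(\cdot)$. After increasing $A$, it is therefore enough to treat $r=0$.

We first show that, for any interval $I$ and without any normalization of the $g_k$,
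\begin{equation}\label{eq:loghoeff}
\Psi(I):=\log\bE e^{g_I}\le C\log(2|I|)\,v,\qquad g_I=\sum_{k\in I}g_k,\quad v=\sum_{k\in I}\|g_k\|_\infty^2 .
\end{equation}
We remove gaps recursively, in the manner of \cite{MPR}. Let $a=\sum_I\|g_k\|_\infty$, so that $a^2\le|I|v$. By (A1), the sum over any subinterval has variance at most $Cv$. If $a\le1$, Taylor's formula gives $\Psi(I)\le Cv$. If $a>1$, choose an integer $1\le l\le Ca$ with $\rho(l)e^a\le B$. If $l>|I|/8$, then $\Psi(I)\le a\le Ca^2/|I|\le Cv$. Otherwise the middle half of $I$ contains at least $|I|/(8l)$ disjoint intervals of length $l$. On one of them $\sum\|g_k\|_\infty\le8la/|I|\le Cv$. Removing it leaves intervals $I_1,I_2$ of length at most $\frac34|I|$, and
\[
|\Cov(e^{g_{I_1}},e^{g_{I_2}})|\le\rho(l)\,\|e^{g_{I_1}}-1\|_2\,\|e^{g_{I_2}}-1\|_2\le\rho(l)e^a\|g_{I_1}\|_2\|g_{I_2}\|_2\le Cv.
\]
Since $\Psi\ge0$, it follows that $\Psi(I)\le\Psi(I_1)+\Psi(I_2)+Cv$. Induction proves \eqref{eq:loghoeff}.

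Now let $t=\sqrt{J/\log J}$. Cut the index set into intervals of length $b=\lceil K'J\rceil$, the last possibly shorter, and let $Y_i$ be the sum of $tg_k$ over the $i$th interval. Then $|Y_i|\le\sqrt{bJ}$, so for large $K'$,
\[
\bigl\|\bE(e^{Y_i}\mid Y_{i-2},Y_{i-4},\dots)-\bE e^{Y_i}\bigr\|_2\le\rho(b)e^{\sqrt{bJ}}\le Be^{-cb/2}.
\]
Take $K'$ large depending on $A$. By Chebyshev's inequality, outside an event of probability $Ce^{-AJ}$, every one of these conditional expectations is at most $(1+4^{-J})\bE e^{Y_i}$. Their product over even $i$ is then at most $\exp(1+Ct^2\log(2b))\le e^{K''J}$, by \eqref{eq:loghoeff}. The ratio of $\exp(\sum_{i\text{ even}}Y_i)$ to this product has mean one. Hence $\sum_{i\text{ even}}Y_i\le(K''+A)J$ outside an event of probability $Ce^{-AJ}$. Treat odd $i$ in the same way, and divide by $t$.
\end{proof}

\begin{lem}\label{lem:Delta}
Let $J\ge3$, $m\le N=2^J$ and $\tau\ge0$. Define $\Delta$ as in Proposition~\ref{prop:finite}, for the sequence $\sigma^\tau\omega$ and $\bar H_j=m\bfSigma^2$. Under the assumptions of Theorem~\ref{thm:main},
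\[
\bP\bigl(\Delta>CJ\ell(J)\bigr)\le C/N,
\]
with $C$ independent of $J$, $m$ and $\tau$.
\end{lem}

\begin{proof}
The assumptions are uniform under shifts, so let $\tau=0$. Put $W_{k,0}=\mu(\bfA_k\otimes\bfA_k)$ and $W_{k,r}=\mu(\bfA_k\otimes\bfA_{k+r}+\bfA_{k+r}\otimes\bfA_k)$ for $r\ge1$. By invariance of $\mu$, the matrix $W_{k,r}$ is $\fF_k^{k+r}$-measurable, and $\|W_{k,r}\|\le Ce^{-\gamma r}$ by \eqref{eq:cov}. Let $\hat I$ be the set of times in the blocks of $I$. By (A2), for a sufficiently large constant $A_0$,
\[
\bfV_I-L_I\bfSigma^2=\sum_{r\le A_0J}\ \sum_{k\in\hat I}(W_{k,r}-\bE W_{k,r})+O(\log(L_I+1)).
\]
The last term contributes $O(1)$ to $\sqrt\Delta$. Fix $j$, $r$ and a matrix entry. Let $X\in\bR^{J+1}$ have the coordinates $L_I^{-1/2}\sum_{k\in\hat I}(W_{k,r}-\bE W_{k,r})$, $I\ni j$. For a unit vector $a$, we have
\[
a\cdot X=\sum_kc_k(W_{k,r}-\bE W_{k,r}),\qquad c_k=\sum_{I\ni j}a_IL_I^{-1/2}1_{\hat I}(k).
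\]
The Gram matrix of the sequences $L_I^{-1/2}1_{\hat I}$ is $(2^{-|i-i'|/2})_{i,i'}$, so $\sum c_k^2\le C$. The unit sphere has a $\frac12$-net of at most $5^{J+1}$ points, and $|X|\le2\max a\cdot X$ over this net. Apply Lemma~\ref{lem:conc} with $A$ large, and take a union bound over the net, $j$, $r$ and the entries. Outside an event of probability $C/N$, all the vectors satisfy $|X|\le C(r+1)e^{-\gamma r}\sqrt{J\ell(J)}$. Sum over $r$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main}, \ref{thm:seq} and~\ref{thm:fixed}}\label{sec:end}
We treat separately the components of $\bff$ in the kernel and in the range of $\bfSigma^2$.

\smallskip
\emph{The kernel.} Suppose $\bff$ is scalar, $|\bff|\le1$ and $\bfSigma^2=0$. Fix $\omega$ and $n\ge2$, and let $b=\lceil K'\log n\rceil$ with $K'$ large. The sums $S'_k=\sum_{i<k}\bfA_{i,b}$, $k\le n$, are within $1$ of $\bfS_k$. Let $\tau$ be the first $k$ with $|S'_k|>4b$, and $p=\mu(\tau\le n)$. The variable $1_{\{\tau=k\}}\operatorname{sgn}S'_k$ depends on symbols before time $k+b$. The centered variable $S'_n-S'_{\min(k+3b,n)}$ depends on symbols from time $k+2b$ on. By \eqref{eq:beta},
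\[
\sqrt{p\,\mu(S_n'^2)}\ge\mu\bigl(S'_n\,1_{\{\tau\le n\}}\operatorname{sgn}S'_\tau\bigr)\ge bp-Cn^2e^{-\gamma b}\ge bp-1/n.
\]
Hence $p\le C(1+\bfV_{0,n})/\log^2n$. Averaging over $\omega$ and using (A2), we obtain
\[
\rP\Bigl(\max_{k\le n}|\bfS_k|>C\log n\Bigr)\le C/\log n.
\]
The Borel--Cantelli lemma along $n=2^{2^s}$ gives $\limsup|\bfS_n|/\log n\le C$, $\rP$-almost surely. By Fubini's theorem this holds $\mu$-almost surely for almost every $\omega$.

\smallskip
\emph{The range.} We may now assume that $\bfSigma^2$ is positive definite. Fix $\kappa$ with $2\kappa\le\bfSigma^2\le\kappa^{-1}$. For a large constant $K_1$ and all large $s$, put
\[
J_s=2^s,\qquad N_s=2^{J_s},\qquad m_s=\lceil K_1J_s\ell(J_s)\rceil,\qquad r_s=\lceil K_1J_s\rceil.
\]
Divide time into consecutive windows of lengths $N_sm_s$, the $s$th being preceded by a gap of length $3r_s$. By Lemma~\ref{lem:Delta}, for almost every $\omega$ we have $\Delta\le CJ_s\ell(J_s)$ in all but finitely many windows. If $K_1$ is large, each block of such a window has covariance within $\sqrt{m_s\Delta}\le\kappa m_s$ of $m_s\bfSigma^2$. Proposition~\ref{prop:finite} then applies in the window. It gives an error of at most $CJ_s\sqrt{\ell(J_s)}$ outside an event of probability $C/N_s$.

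Fix such an $\omega$, and let $X_s$ be the vector of the $\bfA_{k,r_s}$ with $k$ in window $s$. By \eqref{eq:approx}, replacing $\bfA_k$ by $\bfA_{k,r_s}$ in all windows causes a bounded total error. By \eqref{eq:beta}, the joint law of $X_s$ and $(X_{s'})_{s'<s}$ is within $Ce^{-\gamma r_s}$ of the product of its two marginals. Berbee's lemma \cite{Berbee} therefore provides, on an extension of the space, independent $X^*_s$ with the same laws as the $X_s$, such that $X_s^*\ne X_s$ has probability at most $Ce^{-\gamma r_s}$.

Attach to each $X_s^*$, independently, the normal vectors of its window, using the coupling of Proposition~\ref{prop:finite}. In the gaps and in the finitely many exceptional windows, use fresh independent normal vectors of covariance $\bfSigma^2$. The resulting $\bfB_k$ are independent, with covariance $\bfSigma^2$. Almost surely, for all large $s$, we have $X_s^*=X_s$, the bound in window $s$ holds, and the $s$th gap contributes at most $CJ_s$ to either sum. So, if $n$ lies in window $s$ or in the gap before it, the error at time $n$ is at most a finite random constant plus
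\[
C\sum_{s'\le s}J_{s'}\sqrt{\ell(J_{s'})}\le CJ_s\sqrt{\ell(J_s)}.
\]
Since $n\ge N_{s-1}$, we have $J_s\le2\log_2n$. This proves item (1) of Theorem~\ref{thm:main}.

For item (2), consider the pairs $(\omega,\pi)$ in which $\pi$ is a joint law of $x$ and $(\bfB_k)$ with the prescribed marginals, under which \eqref{eq:main} holds. They form a Borel set, and almost all of its $\omega$-sections are nonempty. The Jankov--von Neumann theorem \cite[Theorem 18.1]{Kechris} gives a universally measurable choice $\omega\mapsto\pi_\omega$. Integrate it against $\bP$. The law of $(\bfB_k)$ under $\pi_\omega$ does not depend on $\omega$, which gives the asserted independence.

\smallskip
For Theorem~\ref{thm:seq}, use the same windows with $\ell=1$. Window $s$ ends before time $C4^{J_s}$, so for large $K_1$ the hypothesis applies to each of its blocks. Take $\bar H_j=H_j$, for which $\Delta\le C$, and put $\bfB_k=0$ in the gaps. The argument above gives the error $O(\log n)$, and \eqref{eq:cov} gives the statement about covariances.

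For Theorem~\ref{thm:fixed}, note that the billiard entered only through (B1), (B2) and Lemma~\ref{lem:cyl}. The first two hold by \cite{C,CM}. The components of the collision space are now annuli, so the proof of Lemma~\ref{lem:cyl} is carried out in their universal covers. To make successive lifts consistent, take as symbols the domains of smoothness of $F^2$. This replaces $\max(n,r)$ by $\max(n+1,r)$ in the proof of Lemma~\ref{lem:gap}, and affects only constants.\qed

\begin{remark}
The argument for a single map uses only \eqref{eq:approx} and Lemma~\ref{lem:gap}. Both are immediate for H\"older observables of the doubling map, with binary digits as symbols. Normalized Lebesgue measure on a dyadic interval of length $2^{-r}$ plays the part of a family with delay $r$. This confirms the conjecture of \cite{CDKM} for that map. We make no claim for general Young towers.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:sharp}}\label{sec:lower}
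Item (1) is the classical obstruction of B\'artfai and Erd\H{o}s--R\'enyi; see \cite{KMT}. Choose a unit vector $v$ with $s^2=v\cdot\bfSigma^2v>0$, and cut $[0,n)$ into intervals of length $L=\lceil\eta\log n\rceil$. On each, independently, $v\cdot\sum\bfB_k\ge s\sqrt{L\log n}$ with probability at least $n^{-2/3}$. Almost surely, for all large $n$, this happens on some interval. The sum of the $\bfA_k$ there is at most $L\|\bff\|_\infty$. Since $s\sqrt\eta>\eta\|\bff\|_\infty$ for small $\eta$, item (1) follows.

For item (2) we construct a rho-mixing sequence with unusually long runs. We use the Cs\'aki--Fischer theorem \cite[Section 5]{Bradley}: if the sigma-algebras $\mathfrak A_i\vee\mathfrak B_i$ are independent, then the maximal correlation of $\bigvee\mathfrak A_i$ and $\bigvee\mathfrak B_i$ is the supremum of those of the pairs $(\mathfrak A_i,\mathfrak B_i)$. For a law $\nu$ on finite words, let $\rho_\nu(k)$ be its rho-mixing coefficients.

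\begin{lem}\label{lem:word}
There is an absolute constant $C_3$ such that, for every $\eta>0$, there are $L\ge1/\eta$ and a law $\nu$ on $\{0,1\}^L$ with the following properties: $\rho_\nu(k)\le e^{-k}$ for $k\ge1$, the expected number of ones is at most $\eta$, and $\nu(1\cdots1)\ge\exp(-C_3L/\log L)$.
\end{lem}

\begin{proof}
We describe a step that lengthens a word, and then iterate it. Let $\nu$ be a law on words of length $b$ with $\nu(1\cdots1)=q=e^{-g}$, and put $R=b/g$. Let $T$ be the power of two in $[64(1+R),128(1+R))$, and $M=T^2$. Assume that $g$ is large and $M\le\sqrt g$.

\smallskip
\emph{A set function.} A \emph{tile} is a dyadic interval of $[M]=\{1,\dots,M\}$ of length at least $T$. There are $h=1+\log_2T$ sizes of tiles. A set $A$ \emph{holds} the tile $I$ if $|A\cap I|>|I|/2$ and $A$ meets every subinterval of $I$ of length $|I|/T$. Define
\[
\Gamma_0(A)=\frac1{28T}\sum_{I\text{ held by }A}|I|,\qquad \Gamma(A)=\min_{A'\subset A}\Bigl(\Gamma_0(A')+\tfrac14|A\setminus A'|\Bigr).
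\]
These functions have the following properties.
\begin{enumerate}
\item[(i)] $0\le\Gamma(A)\le|A|/4$ and $\Gamma(A\cup\{i\})\le\Gamma(A)+\frac14$. Also $\Gamma(A)=0$ if $|A|\le T/2$.
\item[(ii)] $\Gamma(A_1\cup A_2)\ge\Gamma(A_1)+\Gamma(A_2)$ for disjoint sets. Equality holds if $A_1\subset[1,i_1]$, $A_2\subset[i_2,M]$, $i_1<i_2$ and $|A_1\cup A_2|\le T(i_2-i_1)/2$.
\item[(iii)] $\Gamma([M])=hM/(28T)$.
\end{enumerate}
Property (i) is immediate. For (ii), two disjoint sets cannot hold the same tile. Under the extra conditions, a held tile meeting both sets would have length at least $T(i_2-i_1)$, so the union would be too small to hold it. Thus (ii) is true for $\Gamma_0$ on all subsets, and it passes to $\Gamma$.

For (iii), let $D=[M]\setminus A'$. The tiles for which $A'$ fails the first condition have total length at most $2h|D|\le2T|D|$. A tile for which it fails the second meets a maximal interval $D'\subset D$ with $|I|\le T|D'|$. The tiles of size $s$ meeting $D'$ have total length at most $|D'|+2s$, and the sum of this over tile sizes $s\le T|D'|$ is at most $5T|D'|$. Hence $\Gamma_0([M])-\Gamma_0(A')\le|D|/4$, which proves (iii).

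\smallskip
\emph{The longer word.} Put $w(A)=q^{|A|-\Gamma(A)}$. By (i), $w(A\cup\{i\})\le q^{3/4}w(A)$ for $i\notin A$. For $A\subset Z\subset[M]$ it follows that
\begin{equation}\label{eq:incl}
\Bigl|\sum_{A\subset A'\subset Z}(-1)^{|A'\setminus A|}w(A')-w(A)\Bigr|\le2Mq^{3/4}w(A).
\end{equation}
The alternating sums are therefore positive. By inclusion--exclusion, there is a random set $Y\subset[M]$ that contains each $A$ with probability $w(A)$, and the sum in \eqref{eq:incl} is the probability that $Y\cap Z=A$. Given $Y$, concatenate $M$ independent words of length $b$. The $i$th is $1\cdots1$ if $i\in Y$; otherwise it has law $\nu$ conditioned not to be $1\cdots1$. Call the resulting law $\nu'$. Since $w(\{i\})=q$, each of the $M$ subwords has law $\nu$. By (iii), the new parameters are
\begin{equation}\label{eq:params}
b'=Mb,\qquad g'=Mg\Bigl(1-\frac h{28T}\Bigr),\qquad R'=R\Bigl(1-\frac h{28T}\Bigr)^{-1}.
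\end{equation}

\smallskip
\emph{Mixing.} We claim that
\begin{equation}\label{eq:rho}
\rho_{\nu'}(k)\le(1-\sqrt q)^{-1}\bigl(\rho_\nu(k)+2qe^{-k}\bigr).
\end{equation}
Let the past end at position $a$ and the future begin at position $a+k$, in the subwords $i_1\le i_2$. Only the subwords in $Z=[1,i_1]\cup[i_2,M]$ matter. Split $Z$ into these two intervals if $i_1<i_2$, and into $[1,i_1)$, $\{i_1\}$ and $(i_1,M]$ if $i_1=i_2$. Let $\nu_0$ be the law under which the parts are independent, with their marginals from $\nu'$. Under $\nu_0$, the maximal correlation of past and future is at most $\rho_\nu(k)$, by the Cs\'aki--Fischer theorem.

Let $\pi,\pi_0$ be the laws of $Y\cap Z$ under $\nu',\nu_0$. For $A\subset Z$, let $w_0(A)$ be the product of the values of $w$ on the parts of $A$. Put $n_*=\frac12T\max(1,i_2-i_1)$, so that $n_*\ge\max(32,Tk/(4b))$. By (i) and (ii),
\[
q^{|A|}\le w_0(A)\le w(A)\le q^{3|A|/4},\qquad w_0(A)=w(A)\ \text{ if }|A|\le n_*.
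\]
Inequality \eqref{eq:incl} holds for $w_0$ as well. Hence
\[
\pi\ge(1-\sqrt q)\,\pi_0,\qquad |\pi(A)-\pi_0(A)|\le2^Mq^{\frac34\max(|A|,n_*)}.
\]
Let $f_-,f_+$ be functions of the past and of the future, of unit norm in $L^2(\nu_0)$. The conditional mean of $f_-^2$ given $Y\cap Z=A$ is the same under both laws, and depends only on $A_-=A\cap[1,i_1]$. Under $\nu_0$, the event $Y\cap[1,i_1]=A_-$ has probability at least $\frac12q^{|A_-|}$. So this conditional mean is at most $2q^{-|A_-|}$. The same holds for $f_+$ with $A_+=A\cap[i_2,M]$, and $|A_-|+|A_+|\le|A|+1$. By the Cauchy--Schwarz inequality,
\[
|\nu'(f_-f_+)-\nu_0(f_-f_+)|\le2\cdot4^Mq^{n_*/4-1/2}\le q^{1+n_*/8}\le qe^{-k}.
\]
Here we used $M\le\sqrt g$ and $T\ge64b/g$. Apply this to $\nu_0$-centered $f_\pm$, and again with one of them replaced by $1$. Since $\nu'\ge(1-\sqrt q)\nu_0$ on the subwords in $Z$, their variances under $\nu'$ are at least $1-\sqrt q$. This proves \eqref{eq:rho}.

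\smallskip
\emph{Iteration.} Let $S$ be a large integer. Start with $b_0=1$ and $g_0=S^{10}$, and perform $S$ steps. By \eqref{eq:params}, $g_{j+1}\ge2g_j$, and $R_{j+1}-R_j$ is comparable to $R_j(1+R_j)^{-1}\log T_j$. Thus $R_j\le CS\log S$, and the condition $M_j\le\sqrt{g_j}$ holds throughout. While $R_j<1$ it grows geometrically, so it reaches $1$ within $C\log S$ steps. After that its increments are comparable to $\log T_j$. Consequently $R_S\ge cS$, and $L=b_S$ satisfies
\[
\log L=2\sum_{j<S}\log T_j\le CR_S\le CS\log S .
\]
Therefore $g_S=L/R_S\le C_3L/\log L$. The expected number of ones is $Le^{-S^{10}}$, which tends to zero as $S\to\infty$. A word of length one has $\rho_\nu=0$, and $\sum_je^{-g_j/2}$ is small. So \eqref{eq:rho} gives $\rho_\nu(k)\le e^{-k}$ for the final law.
\end{proof}

We now prove item (2). Fix a small $\eta>0$, and let $\nu_i,L_i$ be given by Lemma~\ref{lem:word} with $2^{-i}\eta$, $i\ge1$. For every $i$ and every $a\in\bZ$, place an independent word with law $\nu_i$ on $[a,a+L_i)$. Let $\omega_k=\mathbf0$ if some word has a one at position $k$. Otherwise let $\omega_k=\bfc$, a fixed nonzero admissible centering. This sequence is stationary. It has $\rho(k)\le e^{-k}$ by the Cs\'aki--Fischer theorem, and $\bP(\omega_0=\mathbf0)\le\eta$.

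Let $\cM_1$ be one component of $\cM$. Put $\bff(\bfc,\cdot)=0$ and $\bff(\mathbf0,\cdot)=f_0=1_{\cM_1}-\mu(\cM_1)$. The limit variance $s^2$ of $f_0$ for the single map $F_{\mathbf0}$ is positive. Otherwise $f_0=u-u\circ F_{\mathbf0}$ for some real $u\in L^2(\mu)$ by \cite[Lemma 2]{S}, and $e^{2\pi\imag u}$ would be an eigenfunction with eigenvalue $e^{2\pi\imag\mu(\cM_1)}\ne1$, contrary to mixing. On the other hand, $\bfA_0$ vanishes unless $\omega_0=\mathbf0$. So \eqref{eq:cov} gives $\bfSigma^2\le C\eta$, with $C$ independent of $\eta$.

Let $L=L_i$ be large, and put $G=C_3L/\log L$. A given interval of length $L$ is a run of $\mathbf0$'s with probability at least $e^{-G}$. Given such a run, let $X$ be the sum of the $\bfA_k$ over it, and $z=\sqrt{G/L}$. By \eqref{eq:mgf},
\[
\log\mu(e^{zX})=(\tfrac12+o(1))s^2G,\qquad \log\mu(e^{2zX})=(2+o(1))s^2G.
\]
The Paley--Zygmund inequality shows that $X\ge(\frac12-o(1))s^2\sqrt{GL}$ with $\mu$-probability at least $e^{-2s^2G}$. Hence, with $A=1+2s^2$, each event
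\[
\mathcal E_j=\Bigl\{\sum_{(4j+1)L\le k<(4j+2)L}\bfA_{k,L}\ge\tfrac13s^2\sqrt{GL}\Bigr\}
\]
has $\rP$-probability at least $e^{-AG}$. The event $\mathcal E_j$ depends only on the centerings and symbols at times in $[4jL,(4j+3)L]$. By \eqref{eq:beta}, applied for fixed $\omega$, and by (A1), distinct events have covariance at most $Ce^{-cL}=o(e^{-2AG})$. Chebyshev's inequality now shows that, with probability tending to one, some $\mathcal E_j$ with $j<H=\lceil e^{2AG}\rceil$ occurs.

With probability tending to one, the sums of the $\bfB_k$ over the same $H$ intervals are all at most $2\sqrt{\bfSigma^2L\log H}\le C\sqrt{\eta GL}$. Fix $\eta$ so that this is at most $\frac16s^2\sqrt{GL}$. Put $n_i=4LH$. Then $\log n_i$ is comparable to $G$, and $\log\log n_i$ is comparable to $\log L$, hence to $L/G$. In view of \eqref{eq:approx}, whatever the coupling,
\[
\max_{n\le n_i}\Bigl|\bfS_n-\sum_{k<n}\bfB_k\Bigr|\ge c\sqrt{GL}\ge c'\log n_i\sqrt{\log\log n_i}
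\]
with probability tending to one. Almost surely this happens for infinitely many $i$, which proves item (2).\qed

\end{document}
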